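# Symplectic non-squeezing for the mass-critical Schrödinger equation on the cylinder

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the cubic nonlinear Schrödinger equation on $\mathbf R\times\mathbf T$ has the symplectic non-squeezing property in $L^2$, with the sharp constant and at every time. In the defocusing case there is no restriction on the ball. In the focusing case the ball lies below the ground state mass. The phase space is scaling critical, and the flow is not weakly continuous, because waves of arbitrarily high frequency act at leading order on the low modes. We keep these resonant interactions, filter out the others, and close the lattice of periodic frequencies into a finite cycle, to which Gromov's theorem applies.

**Contents.** 1. Introduction. 2. Interaction of Fourier modes on the cylinder. 3. Construction of solutions. 4. Justification of the truncations. 5. Bounds for large data. A. An inverse Strichartz inequality. B. Proof of Proposition 1.1.

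## 1. Introduction

### 1.1. Motivation

Let $M=\mathbf R\times\mathbf T$, with $\mathbf T=\mathbf R/2\pi\mathbf Z$. We study
$$
i\partial_tu+\Delta u=\mu F(u),\qquad F(u)=|u|^2u,\quad \mu=\pm1. \tag{NLS}
$$
This equation is Hamiltonian for the symplectic form $\operatorname{Im}\langle\cdot,\cdot\rangle$ of $L^2(M)$. In finite dimensions, Hamiltonian flows obey the following constraint.

**Gromov's theorem** [12]. *Let $\Phi$ be a symplectic diffeomorphism of a finite-dimensional complex Hilbert space. Let $z_*$ be a point, $\ell$ a unit vector, $\zeta\in\mathbf C$ and $0<r<R$. Then some $z$ satisfies $\|z-z_*\|<R$ and $|\langle\ell,\Phi(z)-\zeta\ell\rangle|>r$.*

The extension to Hamiltonian PDEs was initiated by Kuksin [18], for compact perturbations of linear flows. Bourgain [4] treated the cubic NLS on $\mathbf T$, and Colliander, Keel, Staffilani, Takaoka and Tao [8] treated KdV on $\mathbf T$. Mendelson [19] obtained conditional and short-time results in a critical setting. Killip, Visan and Zhang proved non-squeezing for the cubic NLS on $\mathbf R$ [16], and on $\mathbf R^2$ [17], where $L^2$ is critical. No general principle lies behind these results: Abbondandolo [1] has constructed a smooth symplectomorphism of Hilbert space which squeezes a ball.

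In [17] the authors also discuss the periodic counterpart of their theorem. To our knowledge, non-squeezing has remained open for the mass-critical equation on every domain with a periodic direction. The proofs in [16, 17] use the fact that high frequencies have almost no effect on low frequencies. On the cylinder this is false.

**Proposition 1.1.** *There are data $f_j\rightharpoonup f$ in $L^2(M)$, of arbitrarily small mass, whose solutions satisfy the following. For all small $t>0$, $u_j(t)$ has a weak limit which is not a scalar multiple of $u(t)$.*

On $\mathbf T$, weak continuity fails only through a phase factor [20, 21]. On $M$, a wave oscillating in the periodic variable creates a potential which depends on space and time, and no such factor removes it.

### 1.2. Non-squeezing

Set $\mathfrak m_*=+\infty$ if $\mu=1$. If $\mu=-1$, set $\mathfrak m_*=\|W\|_{L^2(\mathbf R^2)}^2$, where $W$ is the positive radial $H^1$ solution of $\Delta W-W+W^3=0$. Data of mass less than $\mathfrak m_*$ generate global solutions, by Proposition 1.4 below.

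**Theorem 1.2.** *Let $u_*,l\in L^2(M)$ with $\|l\|=1$, and let $\zeta\in\mathbf C$, $T>0$ and $0<r<R$. Assume $(\|u_*\|+R)^2\le\mathfrak m_*$. Then there is $u_0\in\mathcal S(M)$ with $\|u_0-u_*\|<R$ such that the solution of* (NLS) *with $u(0)=u_0$ satisfies*
$$|\langle l,u(T)\rangle-\zeta|>r .$$

This goes beyond the results quoted above in three respects.

1. The equation is critical and has a periodic direction.
2. The flow is not weakly continuous, even modulo phase rotations.
3. In contrast with the critical result of [19], the statement is unconditional at all times.

By scaling, the theorem holds on cylinders of any circumference.

**Remark 1.3.** We do not treat $\mathbf T^2$, and that case remains open. There the flow is not uniformly continuous in $L^2$ [14]. Moreover, the resonant quadruples form rectangles with sides of every length, so the localization in Section 2.1 has no analogue.

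### 1.3. Regularized equations and strategy

For $\varepsilon>0$, let $\mathcal M_\varepsilon$ be the set of smooth functions $m(\xi)=g(|\xi-\xi_0|)$, where $\xi_0\in\mathbf R$, $0\le g\le1$ and $|g'(s)|\le\varepsilon/s$. We also write $m$ for the multiplier $m(D_x)$ in the real variable $x$. Consider
$$
i\partial_tu+\Delta u=\mu\, mF(mu). \tag{NLS$_m$}
$$
The choice $m\equiv1$ gives (NLS). For every $j$, the class $\mathcal M_\varepsilon$ also contains a compactly supported function equal to $1$ on $[-j,j]$. Slowly varying multipliers were introduced for this purpose in [17].

We need the following bound, where $V^{4/3}$ is the norm defined in Section 3.2. It controls $L^\infty_tL^2\cap L^4_{t,x,y}$.

**Proposition 1.4.** *For every $\mathfrak m<\mathfrak m_*$ there is $\varepsilon>0$ such that the following holds. If $m\in\mathcal M_\varepsilon$ and $\|u(0)\|^2\le\mathfrak m$, then the solution of* (NLS$_m$) *is global, and $\|u\|_{V^{4/3}([0,T])}\le B(\mathfrak m,T)$.*

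For $m\equiv1$, the small-mass case is due to Takaoka and Tzvetkov [22]. See [7] for large data in Sobolev spaces below $H^1$. We know of no reference for large $L^2$ data, so Section 5 contains a complete proof. It rests on Dodson's theorems.

**Dodson's theorem** [9, 10]. *On $\mathbf R^2$, every solution of* (NLS) *with mass less than $\mathfrak m_*$ is global and belongs to $L^4(\mathbf R\times\mathbf R^2)$.*

The proof of Theorem 1.2 has four steps.

1. We replace (NLS) by (NLS$_m$), with $m$ compactly supported.
2. We discard the strongly non-resonant interactions between periodic modes. What remains is a mean-field term and an interaction of finite range, both invariant under shifts of the mode index.
3. We replace the index set $\mathbf Z$ by $\mathbf Z/P\mathbf Z$. No interaction is lost, since a cycle has no boundary. After a projection in $x$, Gromov's theorem provides a trajectory.
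4. We cut the cycle at a place where this trajectory has little mass.

Steps 3 and 4 are the new point. They construct a solution in which the high frequency waves of the finite-dimensional trajectory are still present. The choice of the cut is a Fourier-side analogue of the way large tori are cut open in [16, 17].

**Notation.** Points of $M$ are $z=(x,y)$. Frequencies are $k=(\xi,n)\in\mathbf R\times\mathbf Z$, with the product of Lebesgue and counting measures. We write $\|\cdot\|$ for $L^2$ norms in space, $\langle f,g\rangle=\int\bar fg$, and $\langle x\rangle=(1+x^2)^{1/2}$. Implicit constants may depend on $T$.

## 2. Interaction of Fourier modes on the cylinder

In this section we fix $m\in C_c^\infty(\mathbf R;[0,1])$ and $K$ such that $\operatorname{supp}m\subset[-K,K]$. Let $E\subset L^2(\mathbf R)$ be the space of functions with Fourier support in $[-K,K]$.

### 2.1. Resonances

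Write $u=e^{it\Delta}\alpha$, with $\alpha=(2\pi)^{-1/2}\sum_n\alpha_n(t,x)e^{iny}$, and set
$$
\Gamma_t(a,b,c)=e^{-it\partial_x^2}m\Big[(me^{it\partial_x^2}a)\,\overline{(me^{it\partial_x^2}b)}\,(me^{it\partial_x^2}c)\Big].
$$
By Bernstein's inequality,
$$
\|\Gamma_t(a,b,c)\|+\|\partial_t\Gamma_t(a,b,c)\|\lesssim_K\|a\|\|b\|\|c\|. \tag{2.1}
$$
Since $n^2-(n+p)^2+(n+p+q)^2-(n+q)^2=2pq$, equation (NLS$_m$) is the case $w\equiv1$ of
$$
i\dot\alpha_n=\frac\mu{2\pi}\sum_{p,q\in\mathbf Z}w(pq)\,e^{2itpq}\,\Gamma_t(\alpha_{n+p},\alpha_{n+p+q},\alpha_{n+q}). \tag{2.2}
$$
The resonant terms are those with $pq=0$. We now fix an integer $Q\ge1$ and take $w(j)=(1-|j|/Q)_+$. Then (2.2) reads $i\dot\alpha=\mathcal N^{\mathbf Z}(t,\alpha)$, where
$$
\begin{aligned}
\mathcal N^G_n(t,\alpha)=\frac\mu{2\pi}\Big[&2\sum_{n'\in G}\Gamma_t(\alpha_{n'},\alpha_{n'},\alpha_n)-\Gamma_t(\alpha_n,\alpha_n,\alpha_n)\\
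&+\sum_{0<|pq|<Q}w(pq)e^{2itpq}\,\Gamma_t(\alpha_{n+p},\alpha_{n+p+q},\alpha_{n+q})\Big].
\end{aligned}
$$
The first line does not depend on how the modes are labelled. In the second line $|p|+|q|\le|pq|+1\le Q$, so this interaction has finite range.

### 2.2. The cyclic model

The last formula makes sense on $\ell^2(G;E)$ both for $G=\mathbf Z$ and for $G=\mathbf Z/P\mathbf Z$. Introduce the weaker norm
$$\|\alpha\|_-^2=\sum_n\|\langle x\rangle^{-1}\alpha_n\|^2 .$$

**Lemma 2.1.** *On bounded subsets of $\ell^2(G;E)$, the map $\mathcal N^G(t,\cdot)$ is bounded, and it is Lipschitz for both $\|\cdot\|$ and $\|\cdot\|_-$. The constants are uniform in $G$ and $t\in[0,T]$. Moreover $\mathcal N^G=\partial H^G/\partial\bar\alpha$, for a smooth real function $H^G(t,\alpha)$ which is invariant under $\alpha\mapsto e^{i\theta}\alpha$.*

*Proof.* Let $\beta=me^{it\partial_x^2}\alpha$. Then $\mathcal N^G=me^{-it\partial_x^2}[\mathsf n_t(\beta(x))]$, where $\mathsf n_t$ is a cubic map on $\ell^2(G)$ whose bounds depend only on $Q$. Bernstein's inequality gives $\sup_x\|\beta(x)\|_{\ell^2}\lesssim_K\|\alpha\|$. The operators $me^{\pm it\partial_x^2}$ are convolutions with Schwartz functions, uniformly for $t\in[0,T]$. They are therefore bounded for both norms, which proves the first assertion.

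For the second assertion, take
$$
H^G=\frac\mu{4\pi}\int\Big[2\Big(\sum_n|\beta_n|^2\Big)^2-\sum_n|\beta_n|^4+\sum_n\sum_{0<|pq|<Q}w(pq)e^{2itpq}\beta_{n+p}\bar\beta_{n+p+q}\beta_{n+q}\bar\beta_n\Big]dx .
$$
The substitution $(n,p,q)\mapsto(n+p,-p,q)$ shows that $H^G$ is real. The substitution $(n,p,q)\mapsto(n+p+q,-q,-p)$ shows that the two conjugated factors contribute equally to $\partial H^G/\partial\bar\alpha$. ∎

In particular, $i\dot\alpha=\mathcal N^G(t,\alpha)$ is an ordinary differential equation which conserves $\|\alpha\|$, and its solutions are global.

### 2.3. Cutting the cycle

**Proposition 2.2.** *Let $\alpha^*$ and $\ell$ have Fourier transforms in $C_c^\infty(\mathbf R\times\mathbf Z)$, with $\|\ell\|=1$. Let $\zeta\in\mathbf C$ and $0<r<R$. Then the system $i\dot\alpha=\mathcal N^{\mathbf Z}(t,\alpha)$ has a solution with $\|\alpha(0)-\alpha^*\|<R$ and $|\langle\ell,\alpha(T)\rangle-\zeta|>r$.*

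*Proof.* Enlarging $K$, we may assume that both Fourier transforms are supported in $\{|\xi|\le K,\ |n|\le n_0\}$. Fix $r'\in(r,R)$ and $\eta>0$. Below, constants are independent of $\eta$ and $P$.

Multiplication by $\langle x\rangle^{-1}$ is compact from $E$ to $L^2(\mathbf R)$. Hence there is a finite-dimensional complex subspace $V\subset E$ which contains all the $\alpha_n^*$ and $\ell_n$, and whose orthogonal projection $\Pi$ satisfies
$$
\|\langle x\rangle^{-1}(1-\Pi)a\|\le\eta\|a\|,\qquad a\in E. \tag{2.3}
$$
Let $G=\mathbf Z/P\mathbf Z$ with $P\ge4(n_0+Q+1)$, and regard $\alpha^*$ and $\ell$ as elements of $V^G$. The system $i\dot\gamma=\Pi\mathcal N^G(t,\gamma)$ on $V^G$ has Hamiltonian $H^G|_{V^G}$, and it conserves the norm. By Gromov's theorem it has a solution with
$$
\|\gamma(0)-\alpha^*\|<R,\qquad|\langle\ell,\gamma(T)\rangle-\zeta|>r'. \tag{2.4}
$$

For an integer $c$, let $Z_c\subset G$ be the set of residues of $c-2Q,\dots,c+2Q$. Averaging over $n_0<c\le P-n_0$, we find such a $c$ with
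$$
\int_0^T\|\mathbf 1_{Z_c}\gamma(t)\|^2dt\lesssim P^{-1}. \tag{2.5}
$$
The set $\mathcal D=\{c-P,\dots,c-1\}$ is a system of representatives of $G$ which contains $\{-n_0,\dots,n_0\}$. Define an isometry $\iota:\ell^2(G;E)\to\ell^2(\mathbf Z;E)$ by $(\iota\gamma)_n=\gamma_{n\bmod P}$ for $n\in\mathcal D$, and $(\iota\gamma)_n=0$ otherwise. Then (2.4) also holds for $\iota\gamma$.

We compare $\iota\mathcal N^G(t,\gamma)$ with $\mathcal N^{\mathbf Z}(t,\iota\gamma)$. The resonant terms coincide. A term with $0<|pq|<Q$ can differ only if, among the integers $n$, $n+p$, $n+q$, $n+p+q$, one belongs to $\mathcal D$ and another does not. In that case all four residues belong to $Z_c$. By (2.1),
$$
\|\iota\mathcal N^G(t,\gamma)-\mathcal N^{\mathbf Z}(t,\iota\gamma)\|\lesssim\|\mathbf 1_{Z_c}\gamma\| .
$$
Together with (2.3) and (2.5), this gives
$$
\int_0^T\big\|i\partial_t(\iota\gamma)-\mathcal N^{\mathbf Z}(t,\iota\gamma)\big\|_-\,dt\lesssim\eta+P^{-1/2}.
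$$
Let $\alpha$ be the exact solution with $\alpha(0)=\iota\gamma(0)$. Lemma 2.1 and Gronwall's lemma yield $\|\alpha(T)-\iota\gamma(T)\|_-\lesssim\eta+P^{-1/2}$. Finally, $|\langle\ell,h\rangle|\le\|\langle x\rangle\ell\|\,\|h\|_-$. We conclude by taking $\eta$ small and $P$ large. ∎

## 3. Construction of solutions

### 3.1. Bilinear estimates

For $\Sigma\subset(\mathbf R\times\mathbf Z)^2$, let $B_\Sigma(f,g)$ be the part of the product $(e^{it\Delta}f)(e^{it\Delta}g)$ which comes from the pairs of frequencies $(k,k')\in\Sigma$.

**Lemma 3.1.** *Let $I$ be an interval of length $\tau\le1$. Let $0<\kappa\le1$, $N\ge1$ and $\Lambda\ge4$. Then $\|B_\Sigma(f,g)\|_{L^2(I\times M)}^2\lesssim\lambda\|f\|^2\|g\|^2$ in each of the following cases:*

* (i) $\Sigma\subset\{|\xi-\xi'|\le\kappa|k-k'|\}$ *and* $\lambda=\kappa+\tau^{1/2}$;
* (ii) $\Sigma\subset\{|k-k'|\le N\}$ *and* $\lambda=\tau N^2$;
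* (iii) $\Sigma\subset\{|\xi|\le N,\ |\xi'|\ge\Lambda N\}$ *and* $\lambda=\Lambda^{-1/2}$;
* (iv) $\Sigma\subset\{|k|\le N,\ |k'|\ge\Lambda N\}$ *and* $\lambda=\Lambda^{-1}+\tau N$.

*Proof.* Assume $I=[0,\tau]$ and set $h=1/\tau$. Multiply by $\psi(t/\tau)$, where $\psi\in\mathcal S(\mathbf R)$, $|\psi|\ge1$ on $[0,1]$ and $\operatorname{supp}\hat\psi\subset[-\frac12,\frac12]$. With $k^+=k+k'$ and $d=k-k'$ we have $2(|k|^2+|k'|^2)=|k^+|^2+|d|^2$. By the Plancherel and Cauchy–Schwarz inequalities, it suffices to bound by $C\lambda h$ the measure of
$$
\{d\in\mathbf R\times\mathbf Z:\ (k,k')\in\Sigma,\ \big||d|^2-\omega\big|\le h\},
$$
uniformly in $k^+$ and $\omega$.

(i) The set is contained in the part of the annulus where $|d_1|\le a:=\kappa\sqrt{\omega+h}$. This region has area $O(\kappa h)$. With $s=\omega-d_2^2\ge-h$, its slice at height $d_2$ has length
$$2\big(\min(\sqrt{s+h},a)-\sqrt{(s-h)_+}\big)_+ .$$
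This is a unimodal function of $s$, and it is $O(\sqrt h)$. The sum over $d_2\in\mathbf Z$ is therefore $O(\kappa h+\sqrt h)$.

(ii) This case is immediate.

(iii) We may take $\tau=1$. Let $L=|\xi^+|\ge(\Lambda-1)N$. Then $|d_1|\in[L-2N,L+2N]$, so each horizontal slice has length $O(1/L)$. Also $d_2^2$ lies in an interval of length $O(NL)$, which leaves $O(\sqrt{NL})$ values of $d_2$.

(iv) The point $d$ lies in a disc of radius $2N$ whose center has modulus at least $(\Lambda-1)N$. The intersection of this disc with the annulus has area $O(h/\Lambda)$. Its vertical slices consist of at most two intervals, so its measure in $\mathbf R\times\mathbf Z$ is $O(h/\Lambda+N)$. ∎

Case (i) with $\kappa=1$ is the Strichartz estimate of [22], whose counting argument we have followed:
$$
\|e^{it\Delta}f\|_{L^4([0,T]\times M)}\lesssim\|f\|. \tag{3.1}
$$

### 3.2. Analytical framework

For a right-continuous function $u:I\to L^2(M)$, where $I\subset[0,T]$, set
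$$
\|u\|_{V^p}=\sup_t\|u(t)\|+\sup_{t_0<\dots<t_J}\Big(\sum_i\|e^{-it_{i+1}\Delta}u(t_{i+1})-e^{-it_i\Delta}u(t_i)\|^p\Big)^{1/p}.
$$
Write $\mathcal IG(t)=\int_0^te^{i(t-s)\Delta}G(s)\,ds$. We shall use four properties.

* **(V1)** $\|u\|_{L^4(I\times M)}\lesssim\|u\|_{V^2}$. This follows from (3.1) and the embedding of right-continuous $V^2$ functions into the atomic space $U^4$, see [13, §2].
* **(V2)** $\mathcal IG$ is continuous, and $\|\mathcal IG\|_{V^{4/3}}\lesssim\|G\|_{L^{4/3}(I\times M)}$. This follows from the dual of (3.1) on each subinterval. The same bound holds with $\|G\|_{L^1L^2}$.
* **(V3)** $\|u\|_{V^2}\lesssim\|u\|_{L^\infty L^2}^{1/3}\|u\|_{V^{4/3}}^{2/3}$.
* **(V4)** Let $u$ be continuous with $\|u\|_{V^{4/3}}\le B$, and let $\delta>0$. There is a partition of $I$ into at most $1+(B/\delta)^{4/3}$ intervals, with left endpoints $t_i$, such that the *piecewise free approximation* $u^\delta(t)=e^{i(t-t_i)\Delta}u(t_i)$ satisfies $\|u-u^\delta\|_{L^\infty L^2}\le\delta$. To see this, start a new interval whenever the distance reaches $\delta$. Since $\|u^\delta\|_{V^{4/3}}\le B$, (V3) gives $\|u-u^\delta\|_{V^2}\lesssim_B\delta^{1/3}$.

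### 3.3. Stability

All our equations have a common form. Let $0\le m\le1$, let $\nu$ be a probability measure on $[0,\pi]$, and set $A_\sigma=me^{i\sigma\partial_y^2}$. Consider
$$
u=e^{it\Delta}f-i\mu\,\mathcal IN(u),\qquad N(u)=\int A_\sigma^*F(A_\sigma u)\,d\nu(\sigma). \tag{3.2}
$$
The choice $\nu=\delta_0$ gives (NLS$_m$). For compactly supported $m$, equation (3.2) is (2.2) with $w(j)=\int e^{2i\sigma j}d\nu(\sigma)$. The weight $(1-|j|/Q)_+$ corresponds to the Fejér measure
$$d\nu_Q=\pi^{-1}\sum_{|j|<Q}\Big(1-\frac{|j|}Q\Big)e^{2i\sigma j}\,d\sigma .$$

Let $\|u\|_X^4=\int\|A_\sigma u\|^4_{L^4(I\times M)}d\nu$. By (V1), (V2) and Hölder's inequality,
$$
\|u\|_X\lesssim\|u\|_{V^2},\qquad\|\mathcal I(N(u)-N(v))\|_{V^{4/3}}\lesssim(\|u\|_X+\|v\|_X)^2\|u-v\|_X, \tag{3.3}
$$
uniformly in $m$ and $\nu$.

The usual contraction argument gives a unique maximal solution, locally in $C(I;L^2)\cap V^{4/3}$. It extends as long as its $X$ norm stays finite, and it exists on $[0,T]$ with a uniform bound if $\|e^{it\Delta}f\|_X$ is small. The mass is conserved, because $\int\langle u,N(u)\rangle dt=\|u\|_X^4$ is real.

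The *defect* of a function $\tilde u$ is
$$\tilde u-e^{it\Delta}\tilde u(0)+i\mu\,\mathcal IN(\tilde u).$$

**Lemma 3.2.** *Let $\tilde u\in C(I;L^2)$, where $I=[0,\tau]\subset[0,T]$, and assume $\|\tilde u\|_{V^{4/3}}\le B$. Suppose that its defect has norm at most $\eta$ in $L^\infty L^2$, that $\|f-\tilde u(0)\|\le\eta$, and that $\eta\le\eta_0(B)$. Then the solution of* (3.2) *exists on $I$, and*
$$\|u\|_{V^{4/3}}\lesssim_B1,\qquad\|u-\tilde u\|_{V^2}\lesssim_B\eta^{1/3},$$
*uniformly in $m$ and $\nu$.*

*Proof.* By (3.3) the defect is $O_B(1)$ in $V^{4/3}$. By (V3) it is therefore $O_B(\eta^{1/3})$ in $V^2$. Split $I$ into $O_B(1)$ intervals $[t_i,t_{i+1}]$ on which $\|\tilde u\|_X\le c$, where $c$ is a small constant. On each of them, $v=u-\tilde u$ satisfies
$$
\|v\|_X\lesssim\|v\|_{V^2}\lesssim\|v(t_i)\|+C_B\eta^{1/3}+(c^2+\|v\|_X^2)\|v\|_X .
$$
A continuity argument and an induction on $i$ give the bound on $v$. The bound on $u$ then follows from (3.3). ∎

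## 4. Justification of the truncations

In this section we take Proposition 1.4 for granted. We fix $\mathfrak m<\mathfrak m_*$ and the corresponding $\varepsilon$.

### 4.1. Filtering the non-resonant interactions

We remove the terms with large $|pq|$ by an integration by parts in time, as is done for non-characteristic phases in multiphase geometric optics [6].

**Lemma 4.1.** *Let $m\in\mathcal M_\varepsilon$ be compactly supported. Let $u$ and $u^Q$ solve* (3.2) *with the same datum $f$, for $\nu=\delta_0$ and $\nu=\nu_Q$ respectively. Then*
$$\sup_{\|f\|^2\le\mathfrak m}\|u-u^Q\|_{L^\infty([0,T];L^2)}\to0\qquad\text{as }Q\to\infty.$$

*Proof.* Denote the two nonlinearities by $N$ and $N_Q$. By Proposition 1.4 and Lemma 3.2, it suffices to show that $\mathcal I(N(u)-N_Q(u))\to0$ in $L^\infty L^2$, uniformly in $f$. By (3.3), replacing $u$ by $u^\delta$ costs $O(\delta^{1/3})$, uniformly in $Q$.

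On an interval where $u^\delta=e^{it\Delta}h$, we must estimate, in $\ell^2_nL^2_x$,
$$
\sum_{pq\ne0}(1-w(pq))\int_{s_1}^{s_2}e^{2itpq}\,\Gamma_t(h_{n+p},h_{n+p+q},h_{n+q})\,dt .
$$
Integrate by parts, and use (2.1) together with $1-w(pq)\le\min(1,|pq|/Q)$. Each term is then bounded by
$$C_K\max(|pq|,Q)^{-1}\|h_{n+p}\|\|h_{n+p+q}\|\|h_{n+q}\|.$$
The map $(n,p,q)\mapsto(n+p,n+p+q,n+q)$ is a bijection of $\mathbf Z^3$. By the Cauchy–Schwarz inequality, the norm is at most $C_K\gamma_Q\|h\|^3$, where
$$\gamma_Q^2=\sum_{pq\neq0}\max(|pq|,Q)^{-2}\to0 .$$
The total error is $O(\delta^{1/3}+\delta^{-4/3}\gamma_Q)$. Let $Q\to\infty$, and then $\delta\to0$. ∎

### 4.2. Removing the cut-off in the real direction

Let $P_K$ denote the orthogonal projection onto the frequencies $|\xi|\le K$.

**Lemma 4.2.** *Let $m_j\in\mathcal M_\varepsilon$ be equal to $1$ on $[-j,j]$, and let $u_j$ solve* (NLS$_{m_j}$) *with mass at most $\mathfrak m$. There are $L_j\to\infty$ such that the solutions $v_j$ of* (NLS) *with $v_j(0)=P_{L_j}u_j(0)$ satisfy*
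$$\|v_j-P_{L_j}u_j\|_{L^\infty([0,T];L^2)}\to0 .$$

*Proof.* The sequence $u_j$ is bounded in $V^{4/3}$. Fix $\delta>0$ and $\Lambda\ge4$. The function $u_j^\delta$ consists of $O(\delta^{-4/3})$ free waves. If $H=H(\delta)$ is large, then one of the bands $\Lambda^{2i}<|\xi|\le\Lambda^{2i+2}$, $1\le i\le H$, contains mass at most $\delta^2$ of each of these waves.

A diagonal argument now gives $K_j,\Lambda_j\to\infty$, with $\Lambda_j^2K_j\le j$, such that
$$
u_j=u_j^\flat+u_j^\sharp+o(1),\qquad u_j^\flat=P_{K_j}u_j,\qquad u_j^\sharp=(1-P_{\Lambda_j^2K_j})u_j .
$$
The error tends to zero in $L^\infty L^2$, and hence in $V^2$ by (V3). Set $L_j=\Lambda_jK_j$.

Let $a_j$ be continuous and bounded in $V^{4/3}$, with $a_j=P_{L_j}a_j$. We claim that
$$
\|a_j\cdot m_ju_j^\sharp\|_{L^2([0,T]\times M)}\to0. \tag{4.1}
$$
Indeed, replace both factors by their piecewise free approximations, which have the same Fourier localization. By (V1) this costs $O(\delta^{1/3})$. The product of the approximations is $O_\delta(\Lambda_j^{-1/4})$, by Lemma 3.1(iii). This proves (4.1).

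Take $a_j=u_j^\flat$, and use the inequality
$$
|F(a+b)-F(a)-F(b)|\lesssim|ab|(|a|+|b|). \tag{4.2}
$$
We obtain $F(m_ju_j)=F(u_j^\flat)+F(m_ju_j^\sharp)+o(1)$ in $L^{4/3}$.

Next, let $a_j$ be any free wave of norm one with $a_j=P_{L_j}a_j$. Then
$$\iint|a_j|\,|m_ju_j^\sharp|^3\le\|a_j\,m_ju_j^\sharp\|_{L^2}\,\|m_ju_j^\sharp\|_{L^4}^2\to0 .$$
By duality, $P_{L_j}\mathcal IF(m_ju_j^\sharp)\to0$ in $L^\infty L^2$.

Finally, $F(u_j^\flat)$ has frequencies $|\xi|\le3K_j\le L_j$, and $P_{L_j}m_j=P_{L_j}$. Therefore, in $L^\infty L^2$,
$$
P_{L_j}m_j\mathcal IF(m_ju_j)=\mathcal IF(u_j^\flat)+o(1)=\mathcal IF(P_{L_j}u_j)+o(1).
$$
Thus the defect of $P_{L_j}u_j$ for (NLS) tends to zero, and Lemma 3.2 applies. ∎

### 4.3. Proof of Theorem 1.2

We slightly decrease $R$, slightly increase $r$, and approximate $u_*$ and $l$ in $L^2$. Since the mass is conserved, we may thus assume that $\hat u_*,\hat l\in C_c^\infty(\mathbf R\times\mathbf Z)$ and that $\mathfrak m:=(\|u_*\|+R)^2<\mathfrak m_*$.

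Fix $r<r'<r''<R$. Choose compactly supported $m_j\in\mathcal M_\varepsilon$ equal to $1$ on $[-j,j]$. For each $j$, choose $Q$ so large that the supremum in Lemma 4.1, for $m=m_j$, is less than $r''-r'$. Apply Proposition 2.2 with $\alpha^*=u_*$, $\ell=e^{-iT\Delta}l$ and radii $r''<R$. The function $e^{it\Delta}\alpha$ solves (3.2) with $\nu=\nu_Q$. Hence the solution $u_j$ of (NLS$_{m_j}$) with the same datum satisfies
$$
\|u_j(0)-u_*\|<R,\qquad|\langle l,u_j(T)\rangle-\zeta|>r' .
$$

Let $v_j$ be the solutions of (NLS) given by Lemma 4.2. For large $j$, the projection $P_{L_j}$ fixes $u_*$ and $l$. Consequently
$$\|v_j(0)-u_*\|<R,\qquad\langle l,v_j(T)-u_j(T)\rangle\to0 .$$
So $v_j$ satisfies both required inequalities when $j$ is large. These inequalities are strict, and the flow is continuous by Lemma 3.2. We may therefore replace $v_j(0)$ by a nearby Schwartz function. ∎

## 5. Bounds for large data

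We now prove Proposition 1.4. The argument combines Bourgain's induction [5], here on the mass, with the Euclidean profiles of Ionescu and Pausader [15].

Call $\mathfrak m$ *admissible* if there are $\varepsilon,\tau,B>0$ such that all solutions of (NLS$_m$) with $m\in\mathcal M_\varepsilon$ and mass at most $\mathfrak m$ exist on $[0,\tau]$ and satisfy $\|u\|_{V^{4/3}}\le B$ there. By conservation of mass, it suffices to show that every $\mathfrak m<\mathfrak m_*$ is admissible. Small masses are admissible.

Suppose that the supremum $\mathfrak m_c$ of the admissible masses is less than $\mathfrak m_*$. Then there are multipliers $m_j\in\mathcal M_{1/j}$ and data $f_j$ with $\|f_j\|^2\le\mathfrak m_c+1/j$ which have the following property. On $I_j=[0,1/j]$, the solution either fails to exist or has $V^{4/3}$ norm larger than $j$. We shall contradict this, passing freely to subsequences.

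### 5.1. Extraction of a profile

By the small data theory, $\|e^{it\Delta}m_jf_j\|_{L^4(I_j\times M)}$ is bounded from below. Apply Proposition A.1 to $m_jf_j$. Galilean transformations with frequency in $\mathbf Z^2$, and spatial translations, preserve our class of equations. We may therefore assume that, for some $N_j\to\infty$ and $t_j\in\mathbf R$,
$$
N_j^{-1}\big|\big(\mathbf 1_{[0,N_j)^2}(D)\,e^{it_j\Delta}m_jf_j\big)(0)\big|\gtrsim1. \tag{5.1}
$$
There are real numbers $c_j$ such that
$$|m_j(N_j\xi)-m_j(N_j\xi')|\le j^{-1}\Big|\log\frac{|\xi-c_j|}{|\xi'-c_j|}\Big| .$$
Along a subsequence, it follows that $m_j(N_j\xi)\to\theta$ for almost every $\xi$, where $\theta\in[0,1]$ is a constant.

For $\varphi\in L^2(\mathbf R^2)$, define $S_j\varphi(z)=N_j\varphi(N_jz)$ on the fundamental domain $-\pi\le y<\pi$. Then $\|S_j\|\le1$, and $S_j^*S_j\to1$ strongly. When $\hat\varphi\in C_c^\infty$, the function $S_j\varphi$ differs by $o(1)$ from the periodization $\tilde S_j\varphi$ of $N_j\varphi(N_j\cdot)$. Periodization commutes with Fourier multipliers. By density, for every $\varphi\in L^2(\mathbf R^2)$ and $s\in\mathbf R$,
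$$
(m_j-\theta)S_j\varphi\to0,\qquad e^{isN_j^{-2}\Delta}S_j\varphi-S_je^{is\Delta}\varphi\to0\qquad\text{in }L^2(M). \tag{5.2}
$$
The second limit is locally uniform in $s$.

In the same way, $N_j^{-1}\mathbf 1_{[0,N_j)^2}(D)\delta_0=S_j\psi+o(1)$, where $\hat\psi$ is a multiple of $\mathbf 1_{[0,1)^2}$. Hence (5.1) gives
$$
S_j^*e^{it_j\Delta}f_j\rightharpoonup\varphi\ne0,\qquad\|\varphi\|^2\le\mathfrak m_c .
$$
Let $s_0=\lim(-N_j^2t_j)\in[-\infty,+\infty]$. If $s_0$ is finite, (5.2) allows us to take $t_j=0$ and $s_0=0$, after changing $\varphi$.

### 5.2. Transfer from the plane

For a function $Y$ on $\mathbf R\times\mathbf R^2$, write $Y^{[j]}(t)=S_jY(N_j^2(t-t_j))$. Then
$$\|Y^{[j]}\|_{L^4}\le\|Y\|_{L^4},\qquad\|N_j^2Y^{[j]}\|_{L^{4/3}}\le\|Y\|_{L^{4/3}},\qquad F(Y^{[j]})=N_j^2F(Y)^{[j]} .$$

**Lemma 5.1.** *Let $\psi\in L^2(\mathbf R^2)$ and $G\in L^{4/3}(\mathbf R^3)$. Set*
$$
Y(s)=e^{is\Delta}\psi+\int_{s_0}^se^{i(s-s')\Delta}G(s')\,ds',\qquad Y_j=e^{i(t-t_j)\Delta}S_j\psi+\mathcal I(N_j^2G^{[j]}).
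$$
*Then $\|Y_j-Y^{[j]}\|_{L^4(I_j\times M)}\to0$ and $\|(m_j-\theta)Y_j\|_{V^2(I_j)}\to0$.*

*Proof.* By (V1), (V2) and the Euclidean Strichartz estimates, both quantities are bounded by $C(\|\psi\|+\|G\|_{L^{4/3}})$. We may thus assume that $\hat\psi$ and the spatial Fourier transform of $G$ are smooth and compactly supported. The second limit then follows from (5.2) and the $L^1L^2$ bound in (V2).

For the first limit, replace $S_j$ by $\tilde S_j$ in the definition of $Y_j$, at a cost $o(1)$. For large $j$, the new function is exactly $\tilde S_jY(s)$, where $s=N_j^2(t-t_j)$. On $\{|s|\le A\}$, it differs from $Y^{[j]}$ by $o(1)$ in $L^4$.

If $A$ is large, then on each half-line $\pm s\ge A$ the function $Y$ is a free wave with Fourier data in $C_c^\infty$. The kernel bound (A.2) gives $\|\tilde S_jY(s)\|_{L^\infty}\lesssim1+N_j/|s|$. Since the $L^2$ norm is bounded, the integral of $|\tilde S_jY|^4$ over $\{t\in I_j,\ |s|\ge A\}\times M$ is $O(|I_j|+1/A)$. Also $\|Y\|_{L^4(|s|\ge A)}\to0$ as $A\to\infty$. Letting $j\to\infty$ and then $A\to\infty$ proves the lemma. ∎

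There is a solution $U\in L^4(\mathbf R^3)$ of
$$
U(s)=e^{is\Delta}\varphi-i\mu\theta^4\int_{s_0}^se^{i(s-s')\Delta}F(U)\,ds' .
$$
Indeed, it exists near $s_0$ by contraction, and Dodson's theorem applies to $\theta^2U$ if $\theta\neq0$.

From now on, $Y_j$ is the function of Lemma 5.1 for $\psi=\varphi$ and $G=-i\mu\theta^4F(U)$. It is bounded in $V^{4/3}$, and
$$
\|m_jY_j-\theta U^{[j]}\|_{L^4(I_j\times M)}\to0. \tag{5.3}
$$
Its defect for (NLS$_{m_j}$) is therefore $i\mu\theta^3(m_j-\theta)\mathcal IF(U^{[j]})+o(1)$. This tends to zero, by Lemma 5.1 with $\psi=0$.

### 5.3. Decoupling from the remainder

Set $g_j=f_j-Y_j(0)$. Then
$$S_j^*e^{it_j\Delta}g_j\rightharpoonup0,\qquad\limsup\|g_j\|^2\le\mathfrak m_c-\|\varphi\|^2<\mathfrak m_c .$$
Hence the solutions $W_j$ of (NLS$_{m_j}$) with data $g_j$ are bounded in $V^{4/3}(I_j)$ for large $j$. Define
$$Z_j(s)=S_j^*m_jW_j(t_j+sN_j^{-2})\qquad\text{for }s\in J_j=N_j^2(I_j-t_j),$$
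and $Z_j(s)=0$ otherwise. This sequence is bounded in $L^4(\mathbf R^3)$.

**Lemma 5.2.** *Along a subsequence, $Z_j\to0$ in $L^2_{\rm loc}(\mathbf R^3)$.*

*Proof.* We first prove precompactness. By (V4), it suffices to treat the functions $S_j^*e^{isN_j^{-2}\Delta}h_j$, with $h_j$ bounded in $L^2$, since multiplication by indicator functions of time intervals preserves precompactness. Fix a compact set $\Omega\subset\mathbf R^3$.

The contribution of the frequencies $|k|\le\Lambda N_j$ is bounded in $C^1$ near $\Omega$, by Bernstein's inequality. For the other frequencies, choose $\psi$ with $\hat\psi\in C_c^\infty(\{|k|<1\})$ and $|e^{is\Delta}\psi|\ge2$ on $\Omega$. Multiply by the free wave with datum $\tilde S_j\psi$, and apply Lemma 3.1(iv) with $\tau=O(N_j^{-2})$. This shows that their contribution has squared $L^2(\Omega)$ norm $O(\Lambda^{-1}+N_j^{-1})$. Precompactness follows.

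We may thus assume that $Z_j\to Z$ in $L^2_{\rm loc}$, and that $F(Z_j)\rightharpoonup F(Z)$ in $L^{4/3}$. We may also assume that the endpoints of $J_j$ converge. The limiting interval $J$ has left endpoint $s_0$, and $Z$ vanishes outside $J$.

Let $\psi\in L^2(\mathbf R^2)$ and $\Psi_j=e^{i(t-t_j)\Delta}S_j\psi$. Let $s$ be an interior point of $J$, and put $t=t_j+sN_j^{-2}$. By (5.2) and Duhamel's formula,
$$
\begin{aligned}
\langle e^{is\Delta}\psi,Z_j(s)\rangle&=\theta\langle\Psi_j(t),W_j(t)\rangle+o(1)\\
&=\theta\langle\psi,S_j^*e^{it_j\Delta}g_j\rangle-i\mu\theta\int_0^t\langle m_j\Psi_j,F(m_jW_j)\rangle\,dt'+o(1).
\end{aligned}
$$
The first term tends to zero. By Lemma 5.1, $m_j\Psi_j=\theta(e^{is\Delta}\psi)^{[j]}+o(1)$ in $L^4$. Rescaling and passing to the limit, we obtain
$$
Z(s)=-i\mu\theta^2\int_{s_0}^se^{i(s-s')\Delta}F(Z)\,ds'\qquad\text{for almost every }s\in J.
$$
The Euclidean Strichartz estimates give $\|Z\|_{L^4((s_0,s)\times\mathbf R^2)}\lesssim\|Z\|_{L^4((s_0,s)\times\mathbf R^2)}^3$. Since $Z\in L^4$, continuity in $s$ forces $Z=0$. ∎

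Approximating $U$ in $L^4$ by test functions, we deduce that
$$\|U^{[j]}\,m_jW_j\|_{L^2(I_j\times M)}=\|UZ_j\|_{L^2(\mathbf R^3)}\to0 .$$
By (5.3), (4.2) and (V2), the defect of $Y_j+W_j$ tends to zero. This function is bounded in $V^{4/3}(I_j)$, and its initial value is $f_j$. By Lemma 3.2, the solutions with data $f_j$ exist on $I_j$ and are bounded in $V^{4/3}(I_j)$. This is the desired contradiction, and Proposition 1.4 is proved. ∎

## Appendix A. An inverse Strichartz inequality

For a dyadic square $\mathcal C\subset\mathbf R^2$ of side $N\ge1$, set
$$f_{\mathcal C}=\mathbf 1_{\mathcal C}(D)f,\qquad\beta_{\mathcal C}(f)=N^{-1}\|e^{it\Delta}f_{\mathcal C}\|_{L^\infty(\mathbf R\times M)}.$$

**Proposition A.1.** *Let $f_j$ be bounded in $L^2(M)$, let $\tau_j\to0$, and assume $\|e^{it\Delta}f_j\|_{L^4([0,\tau_j]\times M)}\gtrsim1$. Then there are dyadic squares $\mathcal C_j$, with sides tending to infinity, such that $\beta_{\mathcal C_j}(f_j)\gtrsim1$ for large $j$.*

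The proof follows the Euclidean scheme of Bégout and Vargas [3], which is based on the following result.

**Tao's bilinear estimate** [23]. *Let $U,V$ be free waves on $\mathbf R^2$ whose Fourier supports lie in $\{|k|\le CN\}$ and are at distance at least $N/2$. For $5/3<p\le2$,*
$$\|UV\|_{L^p(\mathbf R^3)}\lesssim_{C,p}N^{2-4/p}\|U(0)\|\|V(0)\| .$$

On the cylinder we must also control the waves which travel around the circle. Let $\chi\in C_c^\infty(\mathbf R^2)$ and $N\ge1$. By stationary phase, the Euclidean kernel of $e^{it\Delta}\chi(D/N)$ satisfies, for every $A$,
$$
|\mathsf k_t(z)|\lesssim\frac{N^2}{1+N^2|t|}\Big(1+\frac{N|z|}{1+N^2|t|}\Big)^{-A}. \tag{A.1}
$$
Summing over the periods, we find that the kernel on $M$ satisfies
$$
|\mathsf K_t(z)|\lesssim\Big(N+\frac{N^2}{1+N^2|t|}\Big)\Big(1+\frac{|x|}{1+N|t|}\Big)^{-A}. \tag{A.2}
$$

**Lemma A.2.** *Let $\mathcal C,\mathcal C'$ be dyadic squares of side $N\ge1$. Assume that their distance is at most $LN$, and that their projections on the $\xi$-axis are at distance at least $N$. Let $f=f_{\mathcal C}$ and $g=g_{\mathcal C'}$ have norm one. Then, for every interval $I$ of length one,*
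$$
\|(e^{it\Delta}f)(e^{it\Delta}g)\|^2_{L^2(I\times M)}\lesssim_L\big(\beta_{\mathcal C}(f)\beta_{\mathcal C'}(g)\big)^{1/10}+N^{-1/40}.
$$

*Proof.* By symmetry we may assume $I=[0,1]$ and $\mathcal C=[0,N)^2$. Call the two waves $u$ and $v$. Choose a real $\chi$ which equals $1$ on $\mathcal C/N$ and is supported in its $\frac14$-neighborhood. Make the corresponding choice for $\mathcal C'$. For $i=(a,b)\in\{0,\dots,N-1\}\times\mathbf Z$, define
$$
\Omega_i=\big[\tfrac aN,\tfrac{a+1}N\big]\times[b,b+1]\times\mathbf T,\qquad e_i=N^{-2}\max_{\Omega_i}|u|^2,\qquad e_i'=N^{-2}\max_{\Omega_i}|v|^2 .
$$

*Step 1: the local maxima.* If the maximum of $|u|$ on $\Omega_i$ is attained at $(t_i,z_i)$, then $e_i=|\langle\phi_i,f\rangle|^2$, where $\phi_i=N^{-1}e^{-it_i\Delta}\chi(D/N)\delta_{z_i}$. By (A.2),
$$
|\langle\phi_i,\phi_{i'}\rangle|\lesssim
\begin{cases}\langle b-b'\rangle^{-2}&\text{if }|a-a'|\le1,\\[2pt] N^{-1}\big(1+|b-b'|/|a-a'|\big)^{-2}&\text{if }|a-a'|\ge2.\end{cases}
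$$
For a set $S$ of indices, $\sum_{i\in S}e_i$ is at most the norm of the corresponding Gram matrix. We estimate this norm by Schur's test in two ways.

If $S$ involves at most $\sqrt N$ consecutive values of $a$, the norm is $O(1)$. Hence $\sum_ie_i\lesssim\sqrt N$.

For any finite $S$, the norm is at most $C_0(1+|S|/N)$. Taking $S=\{i:e_i\ge2C_0/N\}$, we obtain $\sum_{i\in S}e_i\le2C_0$.

Treating $S$ and its complement separately gives
$$
\sum_ie_i^2\lesssim\beta_{\mathcal C}(f)^2+N^{-1/2}. \tag{A.3}
$$
The same estimate holds for $e_i'$ and $g$.

*Step 2: the local masses.* Let
$$\mathcal W(t)=\iint_{M\times M}\langle x-x'\rangle^{-2}|u(t,z)|^2|v(t,z')|^2\,dz\,dz' .$$
The Fourier coefficients in $y$ of $u$ and $v$ are one-dimensional free waves, up to phase factors, and their frequencies are $N$-separated. For such waves, Plancherel's theorem gives $\|u_nv_{n'}\|^2_{L^2_{t,x}}\lesssim N^{-1}\|f_n\|^2\|g_{n'}\|^2$. The same bound holds after translating one factor in $x$. Hence $\int\mathcal W\,dt\lesssim N^{-1}$.

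Choose $s_a\in[\frac aN,\frac{a+1}N]$ such that $\mathcal W(s_a)$ does not exceed the average of $\mathcal W$ on this interval. Set $\rho_i=\int_M\langle x-b\rangle^{-2}|u(s_a)|^2$, and define $\rho_i'$ in the same way from $v$. Then
$$
\sum_i\rho_i\rho_i'\lesssim\sum_a\mathcal W(s_a)\lesssim1. \tag{A.4}
$$

*Step 3: the estimate on one cell.* Regard $u$ as a periodic function on $\mathbf R^2$, so that $u(t)=\mathsf k_{t-s_a}*u(s_a)$. Let $D_i$ be the disc of radius $C_1$ centered at $(b,0)$, where $C_1=C_1(L)$ is large. Set
$$U(t)=\mathsf k_{t-s_a}*(\mathbf 1_{D_i}u(s_a)).$$
This is a Euclidean free wave of mass $O(\rho_i)$, with frequencies in $N\operatorname{supp}\chi$. In particular $|U|\lesssim N\rho_i^{1/2}$.

For $|t|\le1/N$ and $|z|\ge C_1/2$, the phase in $\mathsf k_t(z)$ is non-stationary, so $\mathsf k_t(z)=O((N|z|)^{-A})$. Thus $|u-U|\lesssim N^{-10}\rho_i^{1/2}$ on $\Omega_i$. We treat $v$ in the same way. Tao's estimate with $p=9/5$ then yields
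$$\|uv\|_{L^p(\Omega_i)}\lesssim N^{2-4/p}(\rho_i\rho_i')^{1/2}.$$
Interpolating with the $L^\infty$ bound, we get
$$
\|uv\|^2_{L^2(\Omega_i)}\lesssim(e_ie_i')^{1/10}(\rho_i\rho_i')^{9/10}.
$$
Sum over $i$, and use Hölder's inequality with (A.3) and (A.4). Since $\beta_{\mathcal C}(f)$ and $\beta_{\mathcal C'}(g)$ are $O(1)$, the lemma follows. ∎

*Proof of Proposition A.1.* Let $\|f\|\le1$, $u=e^{it\Delta}f$, $\tau\le1$, $L\ge3$ and $N_0\ge1$. We use the $\ell^\infty$ distance. Two dyadic squares of the same side $N\in2^{\mathbf Z}$ are called *related* if their distance is at least $LN$, while the distance of their parents is less than $2LN$. Each pair $k\ne k'$ belongs to exactly one product of related squares, and then $|k-k'|\approx LN$.

A related pair is *good* if $N\ge N_0$ and the projections on the $\xi$-axis are at distance at least $N$. On the other related pairs we have $|k-k'|\lesssim LN_0$ or $|\xi-\xi'|\le3L^{-1}|k-k'|$. By Lemma 3.1(i) and (ii), their total contribution to $u^2$ has squared $L^2([0,\tau]\times M)$ norm
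$$O(L^{-1}+\tau^{1/2}+\tau L^2N_0^2).$$

For the good pairs, let $\psi$ be as in the proof of Lemma 3.1. The space-time Fourier transform of $\psi(t)u_{\mathcal C}u_{\mathcal C'}$ is supported where $k^+\in\mathcal C+\mathcal C'$ and the time frequency $\omega$ satisfies $-\omega-|k^+|^2/2\approx L^2N^2$. These sets have overlap $O_L(1)$. Apply Lemma A.2 on each unit time interval, and use
$$\sum\|f_{\mathcal C}\|^2\|f_{\mathcal C'}\|^2\le1,$$
where the sum runs over related pairs. By Hölder's inequality, the contribution of the good pairs has squared norm
$$
\lesssim_L\Big(\sum_{\operatorname{side}(\mathcal C)\ge N_0}\beta_{\mathcal C}(f)^4\Big)^{1/20}+N_0^{-1/40}.
$$

We claim that $\sum\beta_{\mathcal C}(f)^3\lesssim1$, where the sum runs over all dyadic squares of side $N\ge1$. Indeed, $\beta_{\mathcal C}(f)\lesssim N^{-1}\|\hat f\|_{L^1(\mathcal C)}$. Split $\hat f$ according to whether $|\hat f|>1/N$ or not. The first parts form a bounded sequence in $\ell^1$, because
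$$\int|\hat f|\sum_{N>1/|\hat f|}N^{-1}\lesssim\|f\|^2 .$$
The second parts form a bounded sequence in $\ell^3$, by Hölder's inequality and
$$\int|\hat f|^3\sum_{N\le1/|\hat f|}N\lesssim\|f\|^2 .$$
This proves the claim.

Taking $N_0=\tau^{-1/4}$, we arrive at
$$
\|u\|^4_{L^4([0,\tau]\times M)}\le\frac CL+C_L\Big(\tau^{1/160}+\sup_{\operatorname{side}(\mathcal C)\ge\tau^{-1/4}}\beta_{\mathcal C}(f)^{1/20}\Big).
$$
Fix $L$ large and apply this inequality to the normalized sequence $f_j$. ∎

## Appendix B. Proof of Proposition 1.1

Let $a_0(x)$ be a small nonzero multiple of a Gaussian. Let $a$ be the smooth local solution of
$$i\partial_ta+\partial_x^2a=3\mu|a|^2a,\qquad a(0)=a_0 .$$
Set $\mathsf e_j=e^{ijy-ij^2t}$ and $\tilde u_j=(1+\mathsf e_j)a$. Then
$$
F(\tilde u_j)=3|a|^2\tilde u_j+F(a)\big(\bar{\mathsf e}_j+\mathsf e_j^2\big).
$$
After applying $e^{-it\Delta}$, each of the last two terms carries the factor $e^{2ij^2t}$. An integration by parts in time shows that the defect of $\tilde u_j$ is $O(j^{-2})$. Moreover, $\tilde u_j$ is bounded in $V^{4/3}$, by (V2).

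By Lemma 3.2, the solutions $u_j$ with data $f_j=(1+e^{ijy})a_0$ satisfy $u_j(t)\rightharpoonup a(t)$. On the other hand, $f_j\rightharpoonup a_0$. The solution $u$ with datum $a_0$ does not depend on $y$, and
$$
a(t)-u(t)=-2i\mu t\,|a_0|^2a_0+O(t^2).
$$
Since $|a_0|^2a_0$ is not a multiple of $a_0$, the function $a(t)$ is not a multiple of $u(t)$ for small $t>0$. ∎
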